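\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\def\P{\mathcal{P}}
\def\Lk{\mathcal{L}_\kappa}
\def\Circ{\mathbb{S}}

\title{Collapse of the spectral gap under small diffusion in a steady exponentially mixing flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The long-time decay of a tracer that is stirred by a steady incompressible flow and diffuses with diffusivity $\kappa$ is governed by the spectral gap of the advection-diffusion operator.
For contact Anosov flows this gap stays bounded away from zero as $\kappa\to0$.
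A basic question is whether the same holds for every smooth steady flow that mixes exponentially.
The present work gives a negative answer.
We construct a steady, real-analytic, exponentially mixing incompressible flow on a closed three-manifold whose spectral gap is $O(1/|\log\kappa|)$, for every Riemannian metric used to define the diffusion.
We also show that an unbounded number of eigenvalues converge to zero, so that even the leading Ruelle--Pollicott resonance is unstable under noise, and that the flow does not mix exponentially uniformly in $\kappa$.
The example is analytically conjugate to a geodesic flow outside a closed set of zero volume.
\end{abstract}

\section{Introduction}

Stirring homogenises a tracer by drawing it into filaments, which molecular diffusion then erases.
For a steady divergence-free velocity field $u$ on a closed manifold, the concentration $\theta$ satisfies
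\begin{equation}\label{ade}
\partial_t\theta=\Lk\theta:=\kappa\Delta\theta-u\cdot\nabla\theta .
\end{equation}
When $\kappa>0$, the late stages of homogenisation are dominated by the eigenvalues of $\Lk$ nearest the imaginary axis.
Their distance from the axis, leaving aside the eigenvalue $0$, is the \emph{spectral gap}, denoted $\gap(\kappa)$.
In well-mixed flows the persistent patterns, or \emph{strange eigenmodes} \cite{pierrehumbert}, are commonly expected to decay at a rate that remains positive as $\kappa\to0$.

The flow is called \emph{exponentially mixing} if there are $C,\omega>0$ such that mean-zero solutions of (\ref{ade}) with $\kappa=0$ satisfy
\begin{equation}\label{mix}
\|\theta(t)\|_{H^{-1}}\le Ce^{-\omega t}\|\theta(0)\|_{H^1},\qquad t\ge0 .
\end{equation}
It mixes exponentially \emph{uniformly in the diffusivity} if (\ref{mix}) holds, with fixed constants, for all small $\kappa$.
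The problem we address is whether exponential mixing of a smooth steady flow is by itself stable under diffusion: does it imply uniform mixing, or at least a uniform spectral gap?

\emph{Structural} approaches give stability results when more is known about the dynamics.
The isolated spectrum of an Anosov map is stable under noise \cite{BKL}.
For Anosov flows, Dyatlov and Zworski \cite{DZ} proved that the eigenvalues of $\Lk$ converge, locally and with multiplicity, to the Ruelle--Pollicott resonances.
For contact Anosov flows, including geodesic flows in negative curvature, the gap is bounded below uniformly in $\kappa$; see Tao and Zworski \cite{TZ}.
Uniform exponential mixing is known for several random flows \cite{BBPS,CIS}, and uniform polynomial mixing for shear flows \cite{LL}.

\emph{Abstract} approaches, beginning with \cite{CKRZ}, use only the mixing properties of the flow \cite{FI,CZDE}.
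From (\ref{mix}) one obtains $\gap(\kappa)\ge c|\log\kappa|^{-2}$ \cite{CZDE}, and to our knowledge it has not been decided whether any logarithmic loss in the gap really occurs.
The closest negative result we know of is due to Cooperman, Iyer, Rowan and Son \cite{CIRS}.
They construct exponentially mixing flows that do not enhance dissipation, but their velocity fields depend on time and on $\kappa$, and are bounded uniformly only in $C^0$.
Noise can also trap the orbits of piecewise expanding interval maps \cite{BK}; those systems are neither smooth nor invertible.

In this work we answer both questions in the negative, using a single steady real-analytic velocity field on a closed three-manifold.
The flow is exponentially mixing (Theorem \ref{mixthm}), and yet for every Riemannian metric and all small $\kappa$:
\begin{enumerate}
\item $\gap(\kappa)\le C/|\log\kappa|$. In fact, for each $0<\alpha<1/2$, at least $\kappa^{-\alpha}$ eigenvalues lie within $C_\alpha/|\log\kappa|$ of the imaginary axis (Theorem \ref{gapthm}).
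\item At least $|\log\kappa|^{1/4}$ eigenvalues lie in the disk $|\lambda|\le C/\log|\log\kappa|$ (Theorem \ref{zerothm}).
\end{enumerate}
As a consequence, no mixing estimate that is uniform in $\kappa$ can decay faster than $e^{-C\sqrt t}$ (Corollary \ref{unifcor}).

The construction replaces one closed orbit of a geodesic flow by a network of five saddles.
Deterministic trajectories leave the network at exactly the place and time at which they would have left the original saddle, so exponential mixing is unaffected.
The network, however, contains a cycle that can be followed repeatedly only by crossing separatrices.
A diffusing particle close to this cycle completes a circuit, lasting about $|\log\kappa|$, with probability bounded below.
These circuits make the trace of the transfer operator so large that slowly decaying modes must exist.

Several ingredients have a history.
Surfaces assembled from saddle neighbourhoods are the ``atoms'' of \cite{BF}, and analytic volume-preserving modifications at a fixed point appear in \cite{KL}.
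Diffusive crossing of separatrices is the standard transport mechanism in cellular flows \cite{shraiman}.
Logarithmic passage times and random switching in noisy heteroclinic networks are analysed in \cite{SH,bakhtin}.
Positivity of traces is a well-established way to produce resonances; see eg.\ \cite{JZ}.

The paper is organised in the following way.
Section 2 collects the facts we need about kernels and traces.
In Section 3 we construct the flow and prove that it mixes exponentially.
Section 4 bounds from below the contribution of diffusive circuits to the trace, and Section 5 converts this bound into statements about the spectrum and about mixing rates.
Two technical proofs are given in the Appendix.

\section{Spectra and Traces of Advection-Diffusion Operators}

Let $M$ be a closed connected three-manifold with a smooth positive probability measure $m$, and let $u$ be a smooth vector field whose flow $\Phi_t$ preserves $m$.
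Fix any smooth Riemannian metric $g$, with distance $d$, and put $\Delta=\mathrm{div}_m\,\mathrm{grad}_g$.
This is the Laplace--Beltrami operator if $m$ is the volume of $g$, which can be arranged in every conformal class.
We write $\|f\|_s=\|(1-\Delta)^{s/2}f\|_{L^2(m)}$ and
$$\epsilon=\sqrt\kappa .$$
Positive constants $c,C$ may change from line to line, and never depend on $\kappa$.

The transfer operators $\P_t=\P_t^\kappa=e^{t\Lk}$ preserve positivity, constants and integrals.
For $\kappa,t>0$ they have smooth kernels:
$$\P_tf(\eta)=\int p_t(\xi,\eta)f(\xi)\,dm(\xi).$$
The spectrum of $\Lk$ consists of eigenvalues $\lambda_0=0,\lambda_1,\lambda_2,\ldots$, which we always count with algebraic multiplicity.
Since $\re\langle\Lk f,f\rangle=-\kappa\|\nabla f\|_{L^2}^2$ and $\int\Lk f\,dm=0$, the eigenvalue $0$ is simple and all others have negative real part.
We set $\gap(\kappa)=\min_{j\ge1}|\re\lambda_j|$.

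Over bounded times, diffusion spreads a point over a distance of order $\epsilon$ about its trajectory.

\begin{lemma}\label{kernellemma}
For each $t_1\ge1$ there is a $C$ such that, for $1/2\le t\le t_1$ and $0<\kappa\le1$,
$$C^{-1}\epsilon^{-3}\exp\left(-C\,d(\Phi_t\xi,\eta)^2/\epsilon^2\right)\le p_t(\xi,\eta)\le C\epsilon^{-3}.$$
\end{lemma}
\begin{proof}
This is a form of Aronson's estimate; details are in Appendix \ref{appkernel}.
\end{proof}

\begin{lemma}\label{tracelemma}
For $t>0$ and $0<\kappa\le1$,
\begin{equation}\label{trace}
\Tr\P_t=\int p_t(w,w)\,dm(w)=\sum_je^{t\lambda_j},\qquad\mbox{and}\qquad \sum_je^{2\re\lambda_j}\le C\kappa^{-3/2}.
\end{equation}
\end{lemma}
\begin{proof}
The operator $\P_t$ is the square of the Hilbert--Schmidt operator $\P_{t/2}$, which gives the first equality.
Its nonzero eigenvalues are the $e^{t\lambda_j}$, so the second equality is Lidskii's theorem.
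By Weyl's inequality the last sum is at most $\iint p_1^2\,dm\,dm\le\sup p_1$, and Lemma \ref{kernellemma} applies.
Both theorems may be found in \cite{simon}.
\end{proof}

\section{An Exponentially Mixing Flow with a Heteroclinic Cycle}

\subsection{The geodesic flow near a closed orbit}

Let $N=\Gamma\backslash PSL_2(\mathbb{R})$ be the unit tangent bundle of a closed oriented hyperbolic surface, with normalised Haar measure $m_N$.
Write $a_t=\diag(e^{t/2},e^{-t/2})$, and let $\Phi^N_t$ be right multiplication by $a_{t/5}$.
This is the geodesic flow at speed $1/5$.
By Ratner \cite{ratner} there is an $\omega_0>0$ such that
\begin{equation}\label{ratner}
\left|\int(\varphi\circ\Phi_t^N)\,\psi\,dm_N-\int\varphi\,dm_N\int\psi\,dm_N\right|\le Ce^{-\omega_0t}\|\varphi\|_{C^1}\|\psi\|_{C^1},\qquad t\ge0.
\end{equation}

Choose a closed orbit $O$ of least period $\ell\ge1$, and put $\Circ=\mathbb{R}/\ell\mathbb{Z}$.
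After conjugating $\Gamma$ we may assume that $O$ passes through the identity.
For small $x,y$ and $z\in\Circ$, the map
$$(x,y,z)\mapsto\Gamma\,a_{z/5}\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}1&0\\x&1\end{pmatrix}$$
gives analytic coordinates near $O$.
In these coordinates $m_N$ is a constant multiple of $dx\,dy\,dz$, and the flow is generated by
$$\tfrac15X+\partial_z,\qquad\mbox{where }X=x\partial_x-y\partial_y .$$
Rescaling $x$ and $y$, we may assume that the chart contains a neighbourhood of $[-1,1]^2\times\Circ$, with $m_N=c_0\,dx\,dy\,dz$ there.

\subsection{Replacing one saddle by five}

The function $h=xy$ is conserved by $X$.
Define the \emph{block}
$$K=\{(x,y):|x|\le1,\ |y|\le1,\ |h|\le1/2\}.$$
It has two entrances $I^\pm=K\cap\{y=\pm1\}$ and two exits $E^\pm=K\cap\{x=\pm1\}$, each parameterised by $h\in[-1/2,1/2]$.
An orbit of $X$ with $h\ne0$ that enters through $I^\sigma$ leaves through $E^{\sigma\sgn h}$ after time $\log(1/|h|)$.

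Take five copies $K_0,A_+,B_+,A_-,B_-$ of $K$, each carrying the field $X$.
For each sign $\sigma$, glue exits to entrances, matching the values of $h$, as follows:
\begin{equation}\label{glue}
E^\sigma_{K_0}\to I^+_{A_\sigma},\qquad E^+_{A_\sigma}\to I^+_{B_\sigma},\qquad E^-_{A_\sigma}\to I^-_{B_\sigma},\qquad E^+_{B_\sigma}\to I^-_{A_\sigma}.
\end{equation}
Across a glued arc we use the coordinates $(t,h)$, where $t$ is the flow time from the arc.
Thus $t=\log|x|$ on the exit side and $t=-\log|y|$ on the entrance side.
On both sides $X=\partial_t$ and $dx\wedge dy=dt\wedge dh$.
We obtain a compact analytic surface with corners $W$, on which $X$, $h$ and $dx\wedge dy$ are analytic.

Four arcs remain unglued.
We call $I^\sigma_{K_0}$ the entrance $\sigma$ of $W$, and $E^-_{B_\sigma}$ the exit $\sigma$ of $W$.
Let $\mathcal{G}$ be the union of the five saddle points and the eight orbits in $\{h=0\}$ that connect them.
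It is a compact invariant set in the interior of $W$.

\begin{lemma}\label{conjlemma}
There is an analytic diffeomorphism $\Psi:W\setminus\mathcal{G}\to K\setminus\{0\}$ that carries $X$ to $X/5$ and satisfies $\Psi^*(dx\wedge dy)=\frac15\,dx\wedge dy$.
Setting $\Psi(\mathcal{G})=\{0\}$ extends it continuously to $W$.
\end{lemma}
\begin{proof}
Follow an orbit with $h\neq0$ from $I^+_{A_\sigma}$.
We record each block that it crosses, together with the signs of the entrance and exit used.
By (\ref{glue}) the routes are
$$\begin{array}{ll}
h>0:&A_\sigma(+,+),\quad B_\sigma(+,+),\quad A_\sigma(-,-),\quad B_\sigma(-,-);\\
h<0:&A_\sigma(+,-),\quad B_\sigma(-,+),\quad A_\sigma(-,+),\quad B_\sigma(+,-).
\end{array}$$
Both end at $E^-_{B_\sigma}$ after four crossings.
Including the crossing of $K_0$, an orbit that starts at entrance $\sigma$ of $W$ with $h\ne0$ therefore reaches exit $\sigma\sgn h$ after time $5\log(1/|h|)$.
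This is precisely the behaviour of $X/5$ in $K$.
Moreover, the two orbits with a given $h\neq0$ cover all ten segments of that level set in the five blocks.

It follows that $W\setminus\mathcal{G}$ is the union of two relatively open sets: the points whose backward orbit meets an entrance of $W$, and the points whose forward orbit meets an exit of $W$.
Their intersection is $\{h\ne0\}$.
Each set is parameterised by the label of the arc, the value of $h$, and the flow time $t$ from the arc.
The same description applies to $K\setminus\{0\}$ with the field $X/5$.
By the previous paragraph, the two descriptions have the same parameter ranges and the same transition map.
Let $\Psi$ be the identity in these parameters.
The area form is $dt\wedge dh$ on $W$ and $\frac15dt\wedge dh$ on $K$, which gives the formula for $\Psi^*(dx\wedge dy)$.

Finally, the preimage under $\Psi$ of a compact subset of $K\setminus\{0\}$ is compact and disjoint from $\mathcal{G}$.
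Hence $\Psi(w)\to0$ as $w\to\mathcal{G}$.
\end{proof}

Define $M$ by gluing $(\mathrm{int}\,W)\times\Circ$ to $N\setminus O$, using $\Psi\times\mathrm{id}$ on the complement of $\Sigma:=\mathcal{G}\times\Circ$.
Topologically, we have cut out $K\times\Circ$ and sewn in $W\times\Circ$ along the boundary.
Thus $M$ is a closed connected analytic three-manifold.
On the inserted piece we set
\begin{equation}\label{udef}
u=X+\partial_z,\qquad m=\tfrac15c_0\,dx\,dy\,dz .
\end{equation}
By Lemma \ref{conjlemma} these agree on the overlap with the generator of $\Phi^N_t$ and with $m_N$.
We therefore have an analytic probability measure $m$ on $M$ and an analytic, nowhere vanishing vector field $u$ that preserves it.
The natural map $\iota:N\setminus O\to M\setminus\Sigma$ is a volume-preserving analytic conjugacy between $\Phi_t^N$ and $\Phi_t$.
From now on $M$, $m$ and $u$ denote these objects.

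\subsection{Exponential mixing}

\begin{theorem}\label{mixthm}
For every $s>0$ there are $C,\omega>0$ such that
$$\|\theta\circ\Phi_{-t}\|_{-s}\le Ce^{-\omega t}\|\theta\|_s$$
for all $t\ge0$ and all $\theta\in H^s(M)$ with mean zero.
\end{theorem}
\begin{proof}
For $0<r\le1/2$ let $O_r=\{\max(|x|,|y|)<r\}\subset N$.
A point of $N\setminus O_r$ can be moved into the fixed compact set $N\setminus(\mathrm{int}\,K\times\Circ)$ by $\Phi^N_{t'}$, for some $|t'|\le5\log(1/r)$.
We have $\iota=\Phi_{-t'}\circ\iota\circ\Phi^N_{t'}$, and the derivatives of both flows grow at most exponentially in time.
Hence there is a $k\ge1$ with $\|D\iota\|\le Cr^{-k}$ on $N\setminus O_r$.

For $r\le1/4$ take a smooth cutoff $0\le\chi\le1$ that vanishes on $O_r$, equals $1$ outside $O_{2r}$, and has $|\nabla\chi|\le C/r$.
If $\varphi\in C^1(M)$, then $\chi\cdot(\varphi\circ\iota)$ has $C^1$ norm at most $Cr^{-k}\|\varphi\|_{C^1}$.
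It differs from $\varphi\circ\iota$ only on a set of measure $Cr^2$.
By (\ref{ratner}),
$$\left|\int(\varphi\circ\Phi_t)\,\psi\,dm-\int\varphi\,dm\int\psi\,dm\right|\le C\left(r^{-2k}e^{-\omega_0t}+r^2\right)\|\varphi\|_{C^1}\|\psi\|_{C^1}.$$
The choice $r=\frac14e^{-\omega_0t/(2k+2)}$ gives decay at the rate $\omega_1=\omega_0/(k+1)$.

Now let $\varphi,\psi\in H^s$, and project both onto the spectral subspace $\{1-\Delta\le n^2\}$, where $n\ge1$.
This changes $\varphi$ by at most $n^{-s}\|\varphi\|_s$ in $L^2$.
Since $H^3\subset C^1$, the projection has $C^1$ norm at most $Cn^3\|\varphi\|_0$.
The correlation is therefore at most $C(n^6e^{-\omega_1t}+n^{-s})\|\varphi\|_s\|\psi\|_s$.
Take $n=e^{\omega_1t/7}$ and use duality.
\end{proof}

\section{The Effect of Small Diffusion}

Write $A=A_+$ and $B=B_+$.
The connections $E_A^+\to I_B^+$ and $E_B^+\to I_A^-$ form a cycle.
To follow it, a trajectory must cross $B$ from $I^+$ to $E^+$, which requires $h>0$.
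It must then cross $A$ from $I^-$ to $E^+$, which requires $h<0$.
Conservation of $h$ forbids this when $\kappa=0$, but diffusion can change the sign of $h$ whenever $|h|$ is of order $\epsilon$.
In this section we make this observation quantitative, for an arbitrary fixed metric $g$.

\subsection{Passing a saddle}

We work in $A\times\Circ$ or $B\times\Circ$, and write $|\cdot|$ for Euclidean distance in the coordinates $w=(x,y,z)$.
Passing the saddle takes a time of order $|\log\epsilon|$, so iterating Lemma \ref{kernellemma} would lose a power of $\epsilon$.
The next lemma loses only a constant.

\begin{lemma}\label{saddlelemma}
There are $\rho_0\in(0,1)$ and $c>0$ such that the following holds for all small $\epsilon$.
Suppose that $e^{-\ell}\rho_0\le\epsilon e^T\le\rho_0$, and let $\gamma(t)=(0,y_0e^{-t},z_0+t)$ with $|y_0|\le1/2$.
Then there are continuous functions $f_t\ge0$ on $M$, $0\le t\le T$, such that
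\begin{enumerate}
\item $f_t\le\P_{t-t'}f_{t'}$ for $0\le t'\le t\le T$,
\item $f_0\le p_1(\xi,\cdot)$ whenever $d(\Phi_1\xi,\gamma(0))\le\epsilon$,
\item $f_t$ vanishes outside the ball $|w-\gamma(t)|\le\frac14e^{-(T-t)/2}$,
\item $f_T\ge c\,\epsilon^{-2}T^{-1/2}$ on the set
$$F=\{|x|\le\epsilon e^T,\ |y-y_0e^{-T}|\le\epsilon,\ |z-z_0-T|\le4\epsilon\sqrt T\}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
The $f_t$ are truncated Gaussians; they are constructed in Appendix \ref{appsaddle}.
\end{proof}

\subsection{Circuits of the cycle}

Fix the constants $\rho=e^{-\ell}\rho_0$ and $\tau=\log(4/\rho)-1\ge1$.
Given a small $\epsilon$, choose $T$ so that
$$\rho\le\epsilon e^T\le\rho_0\qquad\mbox{and}\qquad T_*:=\tau+T+2\in\ell\mathbb{Z}.$$
This is possible because the first condition defines an interval of length $\ell$.
Both $T$ and $T_*$ equal $\frac12|\log\kappa|+O(1)$.

For $\zeta\in\Circ$ let $D_A(\zeta)\subset A\times\Circ$ and $D_B(\zeta)\subset B\times\Circ$ be the boxes
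$$\{\rho/2\le x\le\rho,\ |y|\le\epsilon,\ |z-\zeta|\le\epsilon\sqrt T\}.$$
They all have the same measure $m_D$, a constant multiple of $\epsilon^2\sqrt T$.
For integers $1\le j\le T/12$, let $Z_j$ be the set of points of $(A\cup B)\times\Circ$ with $|x|\le1/4$ and $e^{-3j}/8\le|y|\le e^{-3j}$.
The sets $Z_j$ are pairwise disjoint.
The kernel
$$p^j_\delta(\xi,\eta)=\int_{Z_j}p_{\tau+1+3j}(\xi,w)\,p_{T-3j+1+\delta}(w,\eta)\,dm(w)$$
describes transitions of duration $T_*+\delta$ that are in $Z_j$ at a prescribed intermediate time.
In particular, $p^j_\delta\le p_{T_*+\delta}$.

\begin{proposition}\label{loopprop}
There is a $q\in(0,1/2]$ such that, for all small $\epsilon$, all $\zeta\in\Circ$, $1\le j\le T/12$ and $|\delta|\le\epsilon\sqrt T$,
$$p^j_\delta(\xi,\eta)\ge q/m_D\qquad\mbox{for }\xi\in D_A(\zeta),\ \eta\in D_B(\zeta).$$
The same holds with $A$ and $B$ interchanged.
\end{proposition}
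\begin{proof}
Write $\xi=(x,y,z)$, and put $\xi'=(x,0,z)$ and $\gamma(t)=\Phi_{\tau+1+t}\xi'$.
The orbit of $\xi'$ leaves its block through $E^+$ at time $\log(1/x)$.
By (\ref{glue}) it then runs along a stable axis of the other block.
In that block $\gamma(t)=(0,y_0e^{-t},z_0+t)$, with
$$|y_0|=\rho/(4x)\in[1/4,1/2],\qquad z_0=z+\tau+1 .$$
Let $f_t$ be given by Lemma \ref{saddlelemma} for this $\gamma$.

The set $U=\{w:d(\Phi_1w,\gamma(0))\le\epsilon\}$ has measure at least $c\epsilon^3$ and lies within distance $C\epsilon$ of $\Phi_\tau\xi$.
By Lemma \ref{kernellemma}, $\int_Up_\tau(\xi,w)\,dm(w)\ge c$.
Property (2) now gives $p_{\tau+1}(\xi,\cdot)\ge cf_0$, and property (1) gives $p_{\tau+1+3j}(\xi,\cdot)\ge cf_{3j}$.

Since $T-9j\ge T/4$, for large $T$ we have $\frac14e^{-(T-3j)/2}\le e^{-3j}/8$.
By property (3), $f_{3j}$ therefore vanishes outside $Z_j$.
Using property (1) again,
\begin{equation}\label{chain}
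p^j_\delta(\xi,\eta)\ge c\,\P_{T-3j+1+\delta}f_{3j}(\eta)\ge c\,\P_{1+\delta}f_T(\eta).
\end{equation}

Write $\Phi_{-1-\delta}\eta=(x',y',z')$.
For small $\epsilon$ we have $0<x'\le\rho/2$, $|y'|\le3\epsilon$ and $|z'-(\zeta-1)|\le2\epsilon\sqrt T$.
Because $T_*\in\ell\mathbb{Z}$, we have $z_0+T=z-1$ in $\Circ$, and so $|z'-z_0-T|\le3\epsilon\sqrt T$.
The ball of radius $\epsilon$ about $(x',y_0e^{-T},z')$ is therefore contained in $F$.
Since $e^{-T}\le\epsilon/\rho$, this ball lies within distance $C\epsilon$ of $\Phi_{-1-\delta}\eta$.
By Lemma \ref{kernellemma}, $p_{1+\delta}(w,\eta)\ge c\epsilon^{-3}$ for $w$ in the ball.
Property (4) now shows that the right-hand side of (\ref{chain}) is at least $c\,\epsilon^{-2}T^{-1/2}$, as required.
\end{proof}

Closing up repeated circuits gives a large trace.

\begin{proposition}\label{traceprop}
For all small $\epsilon$, all integers $k\ge1$ and all $|\delta|\le\epsilon\sqrt T$,
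\begin{equation}\label{bigtrace}
\Tr\P_{2kT_*+\delta}\ge c\,q^{2k}\,\frac{\sqrt T}{\epsilon},
\end{equation}
where $c$ does not depend on $k$ or $\delta$.
\end{proposition}
\begin{proof}
Apply the Chapman--Kolmogorov equation, restricting the intermediate points alternately to $D_A(\zeta)$ and $D_B(\zeta)$.
Proposition \ref{loopprop} gives
$$p_{(2k-1)T_*}(\eta,\xi)\ge q^{2k-1}/m_D\qquad\mbox{for }\eta\in D_B(\zeta),\ \xi\in D_A(\zeta).$$
The same equation and Fubini's theorem give, for each $j$,
$$\int_{Z_j}p_{2kT_*+\delta}(w,w)\,dm(w)=\iint p^j_\delta(\xi,\eta)\,p_{(2k-1)T_*}(\eta,\xi)\,dm(\eta)\,dm(\xi).$$
Restrict the right-hand side to $\xi=(x,y,z)\in Y:=\bigcup_\zeta D_A(\zeta)$ and $\eta\in D_B(z)$.
The result is at least
$$q^{2k}\,\frac{m(Y)}{m_D}=q^{2k}\,\frac{\ell}{2\epsilon\sqrt T}.$$
Now sum over the $\lfloor T/12\rfloor$ disjoint sets $Z_j$ and use (\ref{trace}).
\end{proof}

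\section{Scaling of the Spectrum with $\kappa$}

Throughout this section $u$ is the exponentially mixing field of Section 3, and $g$ is any smooth Riemannian metric on $M$.

\subsection{The spectral gap}

\begin{theorem}\label{gapthm}
For every $0<\alpha<1/2$ there is a $C_\alpha$ such that, for all small $\kappa$,
$$\#\left\{j:\re\lambda_j\ge-\frac{C_\alpha}{|\log\kappa|}\right\}\ge\kappa^{-\alpha}.$$
In particular, $\gap(\kappa)\le C/|\log\kappa|$.
\end{theorem}
\begin{proof}
Let $k$ be the largest integer with $q^{2k}\ge\kappa^{1/2-\alpha}$, and put $t=2kT_*$.
There is a $c_\alpha>0$ such that $t-2\ge c_\alpha|\log\kappa|^2$ for small $\kappa$.
Let $r=2/(c_\alpha|\log\kappa|)$, and let $\mathcal{N}$ be the number of eigenvalues with $\re\lambda_j\ge-r$.
By (\ref{bigtrace}) and (\ref{trace}),
$$c\sqrt T\,\kappa^{-\alpha}\le\Tr\P_t\le\mathcal{N}+e^{-r(t-2)}\sum_je^{2\re\lambda_j}\le\mathcal{N}+C\kappa^{1/2}.$$
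As $T\to\infty$, we conclude that $\mathcal{N}\ge\kappa^{-\alpha}$ for small $\kappa$.
Only one of these eigenvalues is zero.
\end{proof}

\begin{remark}
By Theorem \ref{mixthm} the general estimate of \cite{CZDE} applies to $u$, so that
$$c|\log\kappa|^{-2}\le\gap(\kappa)\le C|\log\kappa|^{-1}.$$
A logarithmic loss in that estimate is thus unavoidable; we do not determine its exact power here.
The geodesic flow itself has a uniform gap \cite{TZ}.
Having a uniform gap is therefore not preserved by volume-preserving conjugacies that are analytic on open sets of full measure.
\end{remark}

\subsection{Eigenvalues near zero}

Theorem \ref{gapthm} leaves open the possibility that the slowly decaying modes all have large imaginary parts, and escape from every compact set as $\kappa\to0$.
Averaging the trace in time shows that the instability is also present at the origin.

\begin{theorem}\label{zerothm}
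There is a $C$ such that, for all small $\kappa$,
$$\#\left\{j:|\lambda_j|\le\frac{C}{\log|\log\kappa|}\right\}\ge|\log\kappa|^{1/4}.$$
\end{theorem}
\begin{proof}
Put $n=\lceil2|\log\kappa|\rceil$, and define $a$ by $q^{6a}=|\log\kappa|^{-1/8}$.
Thus $a$ is a constant multiple of $\log|\log\kappa|$.
Let $k$ be the least integer with $t_0:=2kT_*-na\ge2$.
For small $\kappa$ we have $a\ge3$ and $k\le3a$.
Let $S$ be the sum of $n$ independent random variables, each uniform on $[0,2a]$.
By (\ref{trace}) and dominated convergence,
$$\mathbb{E}\,\Tr\P_{t_0+S}=\sum_je^{t_0\lambda_j}\left(\frac1{2a}\int_0^{2a}e^{t\lambda_j}\,dt\right)^n .$$
As $\re\lambda_j\le0$, the expression in parentheses has modulus at most $\min\{1,1/(a|\lambda_j|)\}$.
If $\mathcal{N}$ is the number of eigenvalues with $|\lambda_j|\le e/a$, then
\begin{equation}\label{upperavg}
\mathbb{E}\,\Tr\P_{t_0+S}\le\mathcal{N}+Ce^{-n}\kappa^{-3/2}\le\mathcal{N}+1 .
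\end{equation}

The density of $S-na$ is symmetric, unimodal and at most $1/(2a)$, and its variance is $na^2/3$.
Hence $|S-na|\le1$ has probability at most $1/3$.
By Chebyshev's inequality, so does $|S-na|>a\sqrt n$.
The remaining probability of at least $1/3$ is carried by a set of length at most $2a\sqrt n$.
By unimodality, the density is at least $1/(6a\sqrt n)$ throughout $[-1,1]$.
Traces are non-negative, so integrating (\ref{bigtrace}) over $|\delta|\le\epsilon\sqrt T$ gives
$$\mathbb{E}\,\Tr\P_{t_0+S}\ge\frac{c\,T\,q^{6a}}{a\sqrt n}\ge\frac{c\,|\log\kappa|^{3/8}}{a}.$$
Comparison with (\ref{upperavg}) completes the proof.
\end{proof}

\begin{remark}
By Theorem \ref{mixthm}, the Laplace transforms of correlations of smooth mean-zero functions are holomorphic in a half-plane $\re\lambda>-\omega$.
The only Ruelle--Pollicott resonance there is the simple one at $0$, which comes from the constants.
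For an Anosov flow with this property, a small disk about $0$ would contain exactly one eigenvalue of $\Lk$ for small $\kappa$ \cite{DZ}.
For our flow, the number of eigenvalues in every such disk tends to infinity.
\end{remark}

\subsection{Mixing rates}

Let $\|\P^\kappa_t\|_{s\to-s}$ denote the norm of $\P_t^\kappa$ from the mean-zero functions in $H^s$ to $H^{-s}$.
It is the same for real and for complex functions.

\begin{corollary}\label{unifcor}
For each integer $s\ge1$ there is a $C_s$ such that, for all large $t$ and $\kappa=e^{-\sqrt t}$,
\begin{equation}\label{stretched}
\|\P_t^\kappa\|_{s\to-s}\ge e^{-C_s\sqrt t}.
\end{equation}
Moreover, for a residual set of smooth mean-zero $\theta$, there are no constants $C,\omega,\kappa_0>0$ such that $\|\P^\kappa_t\theta\|_{-1}\le Ce^{-\omega t}$ for all $t\ge0$ and $0<\kappa\le\kappa_0$.
\end{corollary}
\begin{proof}
By Theorem \ref{gapthm} there is a smooth mean-zero eigenfunction $f$ whose eigenvalue satisfies $|\re\lambda|\le C/|\log\kappa|\le1$.
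Let $i\ge0$ be an integer.
The operator $u\cdot\nabla$ is skew-adjoint, and its commutator with $(1-\Delta)^i$ has order at most $2i$.
Hence $|\re\langle u\cdot\nabla f,(1-\Delta)^if\rangle|\le C\|f\|_i^2$.
Pairing $\Lk f=\lambda f$ with $(1-\Delta)^if$ and taking real parts gives $\kappa\|f\|_{i+1}^2\le C\|f\|_i^2$.
Thus $\|f\|_s^2\le C\kappa^{-s}\|f\|_0^2$.
Since $\|f\|_0^2\le\|f\|_s\|f\|_{-s}$,
$$\|\P_t^\kappa\|_{s\to-s}\ge e^{t\re\lambda}\,\frac{\|f\|_0^2}{\|f\|_s^2}\ge c\,\kappa^s\,e^{-Ct/|\log\kappa|}.$$
Setting $\kappa=e^{-\sqrt t}$ gives (\ref{stretched}).

For each integer $n\ge1$, consider the smooth mean-zero $\theta$ with $\|\P^\kappa_t\theta\|_{-1}\le ne^{-t/n}$ for all $t\ge0$ and $0<\kappa\le1/n$.
They form a closed, convex, symmetric set in the $C^\infty$ topology.
If this set had an interior point, it would contain all smooth mean-zero functions in some $H^s$ ball about $0$, contradicting (\ref{stretched}).
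The union of these sets is therefore meagre.
\end{proof}

\appendix
\section{Proofs}

\subsection{Kernel bounds over bounded times}\label{appkernel}

\begin{proof}[Proof of Lemma \ref{kernellemma}]
We use Aronson's estimate \cite{aronson}; for versions on manifolds see \cite{SC,sturm}.
Let $g_r$ be a smooth family of metrics with $L^{-1}g\le g_r\le Lg$ for $0\le r\le r_0$, where $r_0\le L$.
Then the fundamental solution $H_r$ of $\partial_rv=\mathrm{div}_m\,\mathrm{grad}_{g_r}v$, started at time $0$, satisfies
$$C^{-1}r^{-3/2}e^{-Cd(\xi,\eta)^2/r}\le H_r(\xi,\eta)\le Cr^{-3/2},\qquad0<r\le r_0 .$$
Here $C$ depends only on $L$ and $(M,g,m)$, and not on any derivatives of $g_r$.

If $\theta$ solves (\ref{ade}), then $v=\theta(t)\circ\Phi_t$ solves this equation with $r=\kappa t$ and $g_r=\Phi_t^*g$, because $\Phi_t$ preserves $m$.
For $t\le t_1$ we may take $L$ independent of $\kappa$.
Finally, $p_t(\xi,\eta)=H_{\kappa t}(\xi,\Phi_{-t}\eta)$ and $d(\xi,\Phi_{-t}\eta)\le C\,d(\Phi_t\xi,\eta)$.
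\end{proof}

\subsection{A Gaussian subsolution near a saddle}\label{appsaddle}

\begin{proof}[Proof of Lemma \ref{saddlelemma}]
The balls $|w-\gamma(t)|\le1/4$ lie in the interior of the block times $\Circ$.
As $\ell\ge1$, we may treat $z$ as a real coordinate on them.
By (\ref{udef}), on these balls
$$u(w)=\Lambda w+(0,0,1),\qquad\Lambda=\diag(1,-1,0),\qquad\Delta=\sum_{i,j}a^{ij}\partial_i\partial_j+b\cdot\nabla .$$
Fix $a_0,a_1>0$ such that $2a_0I\le a\le a_1I$, $|b|\le a_1$, and $a$ is $a_1$-Lipschitz in operator norm.
We will choose constants $v_0$, $\beta_0$, $R$ and $\rho_0$, in that order, and then take $\epsilon$ small.

\emph{The Gaussian.}
For $0<\beta_0\le a_0$, put $\beta(t)=\beta_0e^{-(T-t)/2}$ and $\bar a(t)=a(\gamma(t))-\beta(t)I$.
Then $a_0I\le\bar a\le a_1I$.
Define
$$V(t)=v_0e^{2t\Lambda}+2\int_0^te^{(t-r)\Lambda}\,\bar a(r)\,e^{(t-r)\Lambda}\,dr,$$
$$Q(t,w)=\epsilon^{-2}(w-\gamma(t))^\top V(t)^{-1}(w-\gamma(t)),\qquad G=\epsilon^{-3}(\det V)^{-1/2}e^{-Q/2}.$$
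We have $\dot\gamma=u(\gamma)$, $\dot V=\Lambda V+V\Lambda+2\bar a$ and $\Tr\Lambda=0$.
Thus $G$ is the usual Gaussian solution of the Fokker--Planck equation
\begin{equation}\label{frozen}
\partial_tG+u\cdot\nabla G=\kappa\sum_{i,j}\bar a^{ij}\partial_i\partial_jG .
\end{equation}

By Lemma \ref{kernellemma} with $t_1=1$, we can fix $v_0,c_1>0$ so small that
\begin{equation}\label{initial}
p_1(\xi,w)\ge c_1G(0,w)\quad\mbox{whenever }d(\Phi_1\xi,\gamma(0))\le\epsilon\mbox{ and }|w-\gamma(0)|\le1/4 .
\end{equation}
Replacing $\bar a$ by $a_0I$ and by $a_1I$ in the definition of $V$ gives
\begin{equation}\label{Vbounds}
C_0^{-1}\diag(e^{2t},1,1+t)\le V(t)\le C_0\diag(e^{2t},1,1+t),
\end{equation}
where $C_0\ge1$ depends only on $v_0,a_0,a_1$.

Now set $\beta_0=\min\{a_0,1/(24C_0)\}$.
Choose $R>0$ so large that $R^2\ge18C_0$ and
$$c_2:=C_0^{-3/2}e^{-1-9C_0}-C_0^{3/2}e^{-R^2/2}>0 .$$
Finally, define $\rho_0$ by $C_0^{1/2}R\rho_0=\min\{1/4,\beta_0/a_1\}$.

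\emph{The subsolution.}
Consider the tube
$$\Omega=\{(t,w):0\le t\le T,\ Q(t,w)\le R^2+4(T-t)\}.$$
Since $R\ge2$, we have $R^2+4(T-t)\le R^2e^{T-t}$.
By (\ref{Vbounds}) and $\epsilon e^T\le\rho_0$, points of $\Omega$ satisfy
\begin{equation}\label{radius}
|w-\gamma(t)|\le C_0^{1/2}\epsilon e^t\,Re^{(T-t)/2}\le\min\{1/4,\beta_0/a_1\}\,e^{-(T-t)/2}.
\end{equation}
In particular, $0\le a(w)-\bar a(t)\le2\beta(t)I$ on $\Omega$.

Put $\varpi=\epsilon^{-1}V^{-1}(w-\gamma)$.
Then $\kappa\nabla G=-\epsilon\varpi G$ and $\kappa\nabla^2G=(\varpi\varpi^\top-V^{-1})G$.
By (\ref{Vbounds}), $|\varpi|^2\le C_0Q$ and $\Tr V^{-1}\le3C_0$.
Using (\ref{frozen}), on $\Omega$ we obtain
\begin{eqnarray*}
\frac{(\Lk-\partial_t)G}{G}&=&\Tr\left[(a-\bar a)(\varpi\varpi^\top-V^{-1})\right]-\epsilon\,b\cdot\varpi\\
&\ge&-6C_0\beta(t)-a_1\epsilon\sqrt{C_0(R^2+4T)}\ =:\ -\nu(t).
\end{eqnarray*}
We have $\int_0^T6C_0\beta\,dt\le12C_0\beta_0\le1/2$, and $\epsilon T^{3/2}\to0$.
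Hence $\int_0^T\nu\,dt\le1$ for small $\epsilon$.
Let $G_*=\epsilon^{-3}e^{-T}(1+T)^{-1/2}$, and define
$$\tilde G(t,w)=e^{-\int_0^t\nu}\,G(t,w)-C_0^{3/2}e^{-R^2/2}G_* .$$
Constants solve (\ref{ade}), so $\partial_t\tilde G\le\Lk\tilde G$ on $\Omega$.

On the lateral boundary $Q=R^2+4(T-t)$, the bounds (\ref{Vbounds}) give
$$G\le C_0^{3/2}e^{-R^2/2}G_*\;e^{-(T-t)}\left(\frac{1+T}{1+t}\right)^{1/2}\le C_0^{3/2}e^{-R^2/2}G_* ,$$
and so $\tilde G\le0$ there.
Define $f_t=c_1\max\{\tilde G(t,\cdot),0\}$ inside the tube, and $f_t=0$ outside it.
These functions are continuous.

\emph{Properties (1)--(4).}
The function $\P_{t-t'}f_{t'}$ is a non-negative solution of (\ref{ade}), continuous down to $t=t'$.
It dominates $c_1\tilde G$ on the initial and lateral boundaries of $\Omega\cap\{t\ge t'\}$.
By the parabolic maximum principle it dominates $c_1\tilde G$ throughout this set, which proves (1).
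Property (2) follows from (\ref{initial}), and property (3) from (\ref{radius}).
For $w\in F$, (\ref{Vbounds}) gives $Q(T,w)\le18C_0\le R^2$.
Thus $(T,w)\in\Omega$ and $f_T(w)\ge c_1c_2G_*$.
Since $\epsilon e^T\le1$ and $T\ge1$, we have $G_*\ge\epsilon^{-2}(2T)^{-1/2}$, which proves (4).
\end{proof}

\end{document}
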